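\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Explore}{\textsf{Explore}}

\title{Testing hereditary properties in minor-free graphs\\ of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the testing of hereditary properties in sparse graphs with no bound on the degrees. Every monotone property is known to be testable on every proper minor-closed class. Hereditary properties are harder, because local exploration cannot tell whether two high-degree vertices are adjacent. Peng and Yu (2026) tested induced-$H$-freeness on outerplanar graphs with $\mathrm{poly}(1/\eps)$ queries, and left planar graphs open.

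We prove that every hereditary property is testable with one-sided error on every proper minor-closed class, using only degree and neighbor queries. The polynomial bound does not survive: for one fixed graph $H$, testing induced-$H$-freeness on planar graphs takes $2^{\Omega(\eps^{-1/2}/\log(1/\eps))}$ queries. On a class of bounded expansion, where every non-induced subgraph is known to be testable, the same $H$ takes $\Omega(\sqrt n)$ queries. This last obstacle is due entirely to the hidden pairs. Once adjacency queries are allowed, every finite family of forbidden induced subgraphs is testable on every class of bounded expansion.
\end{abstract}

\section{Introduction}

A property tester has query access to a graph and must decide whether it has a property $\calP$ or is $\eps$-far from having it. The property is \emph{testable} if the number of queries can be bounded independently of the size of the graph. The tester has \emph{one-sided error} if it never rejects a graph that has the property.

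In the dense graph model~\cite{GGR98}, Alon and Shapira~\cite{AS08} proved that every \emph{hereditary} property, meaning one that is closed under taking induced subgraphs, is testable with one-sided error. In the bounded-degree model~\cite{GR02}, Czumaj, Shapira and Sohler~\cite{CSS09} proved the same for inputs from a non-expanding class, such as the planar graphs.

Less is known for sparse graphs of unbounded degree. Czumaj, Monemizadeh, Onak and Sohler~\cite{CMOS19} tested bipartiteness of planar graphs, and asked which properties are testable in minor-free graphs. Czumaj and Sohler~\cite{CS19} showed that $H$-freeness is testable in such graphs for every $H$, and Esperet and Norin~\cite{EN22} extended this to all monotone properties. The result on $H$-freeness was then carried to all classes of bounded expansion~\cite{HKMPV25,AGLLR25}. Lachish, Levi, Newman and Reidl~\cite{LLNR26} determined the forbidden families for which it holds in graphs of bounded degeneracy.

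All of these results concern monotone properties, whose violations are witnessed by edges alone. A witness for a hereditary property also contains non-edges. If two of its vertices are \emph{hubs}, that is, have high degree, then no bounded number of neighbor queries reveals whether they are adjacent. Peng and Yu~\cite{PY26} recently obtained a constant-query tester for induced-$H$-freeness on outerplanar graphs. These graphs can be cut into components with at most one hub each. As Peng and Yu point out, this fails already for the planar graph $K_{2,N}$, and an extension to planar graphs has to deal with several hubs and the non-edges between them.

In this paper we settle the planar case, for all hereditary properties and all excluded minors. We also show what the hidden pairs of hubs cost.

\subsection{Our results}

The \emph{adjacency-list model} allows degree queries and queries for the $i$-th neighbor of a vertex. The weaker \emph{random neighbor model} only returns a uniform neighbor of a given vertex. A \emph{pair query}, which neither model allows, asks whether two vertices are adjacent.

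\begin{theorem}[main theorem]\label{thm:main}
Let $\calC$ be a proper minor-closed class and let $\calP$ be a hereditary property. Then $\calP$ is testable on $\calC$ with one-sided error in the adjacency-list model, and with two-sided error in the random neighbor model. Both testers reject, with probability at least $2/3$, every graph of $\calC$ that is $\eps$-far from $\calP\cap\calC$.
\end{theorem}

For example, one can test whether a planar graph is perfect, chordal, or a line graph. In the random neighbor model two-sided error cannot be avoided, even for induced-$P_3$-freeness~\cite{PY26}.

On outerplanar graphs, the testers of~\cite{PY26} make $\eps^{-O_H(1)}$ queries. No such bound holds on planar graphs. Moreover, the theorem of~\cite{HKMPV25,AGLLR25} on classes of bounded expansion is false for induced subgraphs.

\begin{theorem}\label{thm:lb}
There is a connected planar graph $H$ for which the following bounds hold in the adjacency-list model, for infinitely many $n$, even with two-sided error.
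\begin{enumerate}[(a)]
\item For all small $\eps$, testing induced-$H$-freeness on planar graphs takes $2^{\Omega(\eps^{-1/2}/\log(1/\eps))}$ queries.
\item For some constant $\eps>0$, testing induced-$H$-freeness on graphs with no subdivision of $K_5$ takes $\Omega(\sqrt n)$ queries.
\end{enumerate}
\end{theorem}

The class in (b) has bounded expansion. Pair queries restore testability on all such classes.

\begin{theorem}\label{thm:pair}
Let $\calC$ be a class of bounded expansion and let $\calF$ be a finite family of graphs. Then induced-$\calF$-freeness is testable on $\calC$ with one-sided error, using random neighbor queries and pair queries.
\end{theorem}

\subsection{Technical Overview}

A sparse graph has few hubs, and therefore few edges between hubs. These edges are invisible to the tester, but they are also almost free to change. We treat them as unknowns. The tester of Theorem~\ref{thm:main} rejects if no way of filling in the unknown pairs puts the explored graph in $\calP\cap\calC$. Having such a completion is itself a hereditary property, and it depends only on what the tester can see.

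The main step is then a removal lemma for induced subgraphs. Either the forbidden copies can all be hit by vertices of small total degree, or a bounded exploration finds one. Here we use the central idea of~\cite{LLNR26}. An exploration cannot follow one copy through a hub, since it leaves the hub along a different copy. However, a large family of copies can be thinned until certain pairs of roles are \emph{locked}: the vertex in the first role determines the vertex in the second. Pieces of different copies then agree wherever they have to be glued. We add two things to this scheme.
\begin{itemize}
\item \textbf{Locking by random walks.} We measure how strongly one vertex determines another by the probability that a short walk leads from the first to the second. This notion is transitive and reversible. It applies to copies that are disconnected, or that share edges between hubs.
\item \textbf{Keeping the glued copy induced.} We thin the family further, so that every higher neighbor of a copy that lies outside the copy is excluded from all roles. Gluing then creates no extra edges.
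\end{itemize}
For Theorem~\ref{thm:pair} we also look for a gap among the strengths of the locks, in analogy with the degree gap of~\cite{LLNR26}.

The lower bounds run the first idea backwards. Since the pairs of hubs behave like Boolean variables, one forbidden induced subgraph can impose arbitrary local constraints on them. Encoding random linear equations gives Theorem~\ref{thm:lb}(b). Encoding recursive secret sharing by planar circuits gives Theorem~\ref{thm:lb}(a).

\subsection{Related work}

With a degree bound, every property of minor-free graphs is testable with two-sided error~\cite{NS13}. Without one, every property of forests~\cite{KY14} and of outerplanar graphs~\cite{BKN16} can be tested with $\mathrm{poly}(\log n)$ adjacency-list queries. In graphs of bounded degeneracy, already $C_4$-freeness needs $\Omega(n^{1/4})$ queries, even with pair queries~\cite{ELR24}.

Besides the role coloring, locking and density cleaning of~\cite{LLNR26}, we borrow several other ideas. Passing to bounded treedepth and then bounding the obstructions by well-quasi-ordering is the method of Esperet and Norin~\cite{EN22}. Reassembling non-induced copies in sparse classes goes back to~\cite{CS19,HKMPV25,AGLLR25}. The exclusion of outside neighbors is the random separation method of Cai, Chan and Chan~\cite{CCC06}. Reading short adjacency lists by random sampling is done as in~\cite{PY26}. The hard constraint systems are built from the linear equations of Bogdanov, Obata and Trevisan~\cite{BOT02} and from Shamir's secret sharing~\cite{Sha79}.

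\section{Preliminaries and Notations}

Graphs are finite and simple. The input is a graph $G=(V,E)$ on $V=\{1,\ldots,n\}$, and $n$ is known to the tester. It is \emph{$\eps$-far} from $\calP$, where $0<\eps\le1$, if more than $\eps n$ edges must be added or deleted to obtain a member of $\calP$. A tester \emph{on $\calC$} has to be correct only for $G\in\calC$. We count queries only, and a tester may depend on $\eps$ in an arbitrary way.

A graph is \emph{$p$-degenerate} if each of its nonempty subgraphs has a vertex of degree at most $p$. Any $t$ of its vertices then span at most $pt$ edges. We always take $p\ge1$. The \emph{weight} of a vertex is $w(v):=\deg_G(v)+1$, so that $w(V)\le(2p+1)n$.

A graph has \emph{treedepth} at most $D$ if there is a rooted forest on its vertex set in which every vertex has at most $D$ ancestors, counting itself, and every edge joins a vertex to one of its ancestors. A \emph{marked graph} is a graph in which some vertices are marked. Isomorphisms and induced subgraphs of marked graphs respect the marks.

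\begin{fact}[\cite{DDO04,DS20}; see {\cite[Section 2]{EN22}}]\label{fact:fragile}
Let $\calC$ be a proper minor-closed class. Its members are $p$-degenerate for some $p$. For every $\eta>0$ there is $D$ such that every $G\in\calC$ has a set $Z$ of vertices with $w(Z)\le\eta n$ for which $G-Z$ has treedepth at most $D$.
\end{fact}

In~\cite{EN22} this is stated as a list of induced subgraphs of bounded treedepth such that each vertex is missed by only a small fraction of them. The form above follows by averaging.

\begin{fact}[\cite{Din92}; see {\cite[Lemma 6.13]{NO12}}]\label{fact:wqo}
Among infinitely many marked graphs of treedepth at most $D$, one is isomorphic to an induced subgraph of another.
\end{fact}

\begin{definition}[$(h,c)$-sparse]
Let the vertices of a graph be linearly ordered. A vertex $a$ is \emph{$h$-reachable} from $v$ if $a$ is the highest vertex of some path from $v$ to $a$ with at most $h$ vertices. The graph is \emph{$(h,c)$-sparse} if, for some order, at most $c$ vertices are $h$-reachable from each vertex.
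\end{definition}

This is the usual weak reachability. We always take $h\ge2$, so each vertex has fewer than $c$ higher neighbors and the graph is $c$-degenerate. A graph of treedepth $D$ is $(h,D)$-sparse for all $h$, by placing ancestors above their descendants. A class has \emph{bounded expansion} if and only if for every $h$ there is $c$ such that all its members are $(h,c)$-sparse~\cite{Zhu09}. Every class that excludes the subdivisions of a fixed graph has bounded expansion~\cite{NO12}.

\paragraph{Exploration.}
Our testers use the procedure $\Explore(q)$. It starts with one particle at a uniform vertex. In each of $q$ rounds, every particle stays in place and creates a new particle at a uniform vertex, and another at a random neighbor of its position, if there is one. The output is the set $\bS_q$ of occupied vertices. This takes $O(3^q)$ queries.

For the analysis, let $G^+$ be $G$ with a new vertex $o$ that is adjacent to all others, and put $w(o):=n$. Then $w$ is the degree in $G^+$. The \emph{branching walk} starts with one particle at $o$. In each round, every particle stays in place and creates one new particle at a uniform $G^+$-neighbor. Let $\bX_q$ be the set of vertices occupied after $q$ rounds. A step in $G^+$ goes to $o$, or from $o$ to a uniform vertex, or to a uniform $G$-neighbor. So the two processes can be coupled with $\bX_q\setminus\{o\}\subseteq\bS_q$.

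A \emph{search} starts at $o$. In each step it selects a vertex that it has visited, and visits a uniform $G^+$-neighbor of it. The selection may use full knowledge of $G$. By letting step $i$ use the particle created in round $i$, we may assume that the first $q$ steps of a search stay inside $\bX_q$.

\section{Warm-up: a single pair of hubs}

\subsection{Heavy and light vertices}\label{sec:heavy}

Let $G$ be $p$-degenerate, and set
\[
d:=\lceil8p^2/\eps\rceil,\qquad\eta:=\eps/(12d).
\]
A vertex is \emph{heavy} if its degree exceeds $d$, and \emph{light} otherwise. There are at most $2pn/d\le\eps n/(4p)$ heavy vertices. Hence \emph{any} $p$-degenerate graph on the heavy vertices has at most $\eps n/4$ edges.

Consider $K_{2,N}$. It has linearly many edge-disjoint induced copies of $C_4$, and one edge between its two hubs destroys them all. A one-sided tester for induced-$C_4$-freeness that has not ruled out this edge must accept. Now suppose that $K_4$ minus an edge is forbidden as well. Then both choices for the pair of hubs produce a violation, and the tester can reject without knowing which choice is the true one. The next definition captures this.

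\begin{definition}[completable]\label{def:complete}
A marked graph is \emph{completable} if a member of $\calP\cap\calC$ can be obtained from it by adding edges between marked vertices and then forgetting the marks. The \emph{visible graph} $G_0$ is obtained from $G$ by marking the heavy vertices and deleting the edges between them.
\end{definition}

If $\calP$ and $\calC$ are hereditary, then every induced subgraph of a completable graph is completable. If $G\in\calP\cap\calC$, then $G_0$ is completable.

\subsection{Replacing deleted vertices}

We will destroy forbidden copies by deleting vertices, which must then be put back. They cannot always return as isolated vertices. For instance, a star has no induced $P_3\cup K_1$, but a star with an additional isolated vertex does.

\begin{lemma}[padding]\label{lem:pad}
For all $d$ and $h$ there is $n_0$ with the following property. Let $A$ be a marked graph with at least $n_0$ unmarked vertices of degree at most $d$. Then there is a set $T\subseteq V(A)$ with $|T|\le d$ such that, if any number of new unmarked vertices with neighborhood $T$ are added, every induced subgraph with at most $h$ vertices is isomorphic to an induced subgraph of $A$.
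\end{lemma}

\begin{proof}
Consider the closed neighborhoods $N[v]$ of the unmarked vertices of degree at most $d$. Each has at most $d+1$ elements and arises from at most $d+1$ vertices. By the sunflower lemma~\cite{ER60}, for large $n_0$ there are $h+d+1$ of them whose pairwise intersections all equal one set $T$. Discard those with $v\in T$. This leaves vertices $v_1,\ldots,v_h$ such that the sets $N[v_i]\setminus T$ are disjoint and $v_i\in N[v_i]\setminus T$. In particular the $v_i$ are pairwise nonadjacent and $|T|\le d$.

Take an induced subgraph with $a$ old and $b$ new vertices, where $a+b\le h$. At least $b$ of the sets $N[v_i]\setminus T$ contain none of its old vertices. Replacing the new vertices by the corresponding $v_i$ gives an isomorphic induced subgraph of $A$.
\end{proof}

Suppose that we delete from $G$ a set $Y$ with $w(Y)\le3\eta n$. At least $n/2$ light vertices remain. Bringing each vertex of $Y$ back with at most $d$ neighbors changes at most
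\begin{equation}\label{eq:cost}
\sum_{v\in Y}(\deg(v)+d)\le d\,w(Y)\le\eps n/4
\end{equation}
edges in total, counting the deleted ones.

\section{Testing hereditary properties}

Section~\ref{sec:networks} shows that one forbidden induced subgraph can impose arbitrary constraints on the pairs of hubs. Section~\ref{sec:lb} derives the lower bounds from this. Section~\ref{sec:ub}, which is independent of both, proves the upper bounds.

\subsection{Pairs of hubs as variables}\label{sec:networks}

\begin{definition}[network]
A \emph{network} $\Phi$ consists of a graph $\Lambda$ whose nodes have degree $1$ or $3$, a positive integer weight $\omega(x)$ for every node, and, for every node $x$ of degree $3$, an ordering $y_1,y_2,y_3$ of its neighbors and a relation $R_x\subseteq\{0,1\}^3$. An assignment $\alpha:E(\Lambda)\to\{0,1\}$ \emph{violates} $x$ if $(\alpha(xy_1),\alpha(xy_2),\alpha(xy_3))\notin R_x$. The network is \emph{satisfiable} if some assignment violates no node. It is \emph{$\delta$-far} if every assignment violates nodes of total weight more than $\delta\,\omega(\Lambda)$, where $\omega(\Lambda)$ is the total weight of all nodes.
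\end{definition}

Consider two distributions on networks that differ only in their relations. They are \emph{$k$-indistinguishable} if the relations at any $k$ nodes have the same joint law under both.

\begin{lemma}[reduction]\label{lem:red}
There are a connected planar graph $H$ and a constant $C$ with the following property. Let $\calD_0$ and $\calD_1$ be $k$-indistinguishable. Suppose that networks from $\calD_0$ are always satisfiable, and that networks from $\calD_1$ are $\delta$-far with probability at least $9/10$. Then for every integer $t\ge1$ there is an $n$ with $t\le n\le Ct\,\omega(\Lambda)$ such that every adjacency-list $(\delta/C)$-tester for induced-$H$-freeness on $n$-vertex graphs makes more than $\min(k,t/4)$ queries. The inputs used have no subdivision of $K_5$, and they are planar if $\Lambda$ is planar.
\end{lemma}

\paragraph{The graph $H$.}
A \emph{pattern} is a pair $(a,\rho)$, where $a\in\{0,1\}^3$ and $\rho$ is a graph on $\{1,2,3\}$. There are $64$ patterns. We use $69$ labels: $1$, $2$, $3$, \textsf{out}, \textsf{root}, and the patterns. Each label is given its own length $\ell\ge4$. To \emph{label} a vertex means to add a private cycle of that length and join the vertex to all of it.

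An \emph{$i$-link} from $x$ to $y$ is a path $x,g,g',y$ in which $g$ is labeled $i$ and $g'$ is labeled \textsf{out}. The \emph{block} of a pattern $(a,\rho)$ consists of
\begin{itemize}
\item vertices $x,y_1,y_2,y_3$, where $xy_i$ is an edge if and only if $a_i=1$, and $y_iy_j$ is an edge if and only if $ij\in E(\rho)$;
\item an $i$-link from $x$ to $y_i$, for $i=1,2,3$;
\item a \emph{stem}, which is a vertex labeled $(a,\rho)$ and adjacent to $x$.
\end{itemize}
The graph $H$ consists of the $64$ blocks and a vertex labeled \textsf{root} that is adjacent to all stems. It is connected and planar.

The \emph{trigger} of $(a,\rho)$ is obtained from $H$ by deleting the block of $(a,\rho)$, except for its stem and the private cycle of that stem. To \emph{attach} the trigger to a vertex means to join that stem to the vertex.

\paragraph{The inputs.}
The graph $G(\Phi)$ has one \emph{hub} for each node of $\Lambda$, and no edges between hubs. Each node $x$ of degree $3$ receives $t\,\omega(x)$ disjoint \emph{kits}. A kit consists of an $i$-link from $x$ to $y_i$ for each $i$, and one trigger of each pattern, attached to $x$. If $a\in R_x$, then the triggers of the patterns $(a,\rho)$ are \emph{disabled}: all their internal edges are deleted, and only the edge to $x$ stays.

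Each edge $xy$ of $\Lambda$ receives $t$ \emph{slots}. A slot is a pair of new vertices $u,u'$ with the edges $xu$ and $yu'$. Vertex names and the order of the lists are fixed independently of the relations. Kits have constant size, so $t\le n\le Ct\,\omega(\Lambda)$ for a constant $C$.

Given an assignment $\alpha$, the random graph $G(\Phi,\alpha)$ is obtained as follows. For each edge $xy$ with $\alpha(xy)=1$, choose one of its slots uniformly and \emph{switch} it. That is, replace $xu$ and $yu'$ by $xy$ and $uu'$, in the same positions of the lists. Switching changes no degree.

\begin{proof}[Proof of Lemma~\ref{lem:red}]
\emph{The class of the inputs.} Each input arises from $\Lambda$ by replacing edges with parallel paths, attaching planar graphs at single vertices, and adding isolated vertices and edges. So it is planar if $\Lambda$ is. A subdivision of $K_5$ is $2$-connected and not planar, so it would have to lie among the hubs and the parallel paths, with hubs as its branch vertices. But the paths from a hub to four other hubs cannot be otherwise disjoint, since each of them meets one of its at most three neighbors in $\Lambda$.

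\emph{Satisfiable networks.} Let $\alpha$ violate no node. We show that $G(\Phi,\alpha)$ has no induced copy of $H$. If the private cycles are ignored, then all triangles lie among the hubs or among the vertices $x,y_1,y_2,y_3$ of one block. Each such vertex has at most three neighbors of this kind. A vertex on a private cycle has degree $3$. Hence a cycle of length $\ell\ge4$ in the neighborhood of a vertex must be the private cycle of that vertex. It follows that an embedding of $H$ preserves labels and maps private cycles onto private cycles.

So the root of $H$ is mapped to the root of an enabled trigger. Say that this trigger has the pattern $(a,\rho)$ and is attached to the hub $x$, so that $a\notin R_x$. The stem labeled $(a,\rho)$ is mapped to the only neighbor of the root with this label. The only unused neighbor of that vertex is $x$. The neighbors of $x$ labeled $i$ all begin $i$-links from $x$ to $y_i$, and the rest of such a link is forced in the same way. Thus the vertices $x,y_1,y_2,y_3$ of the block of $(a,\rho)$ are mapped to the hubs $x,y_1,y_2,y_3$. If the copy is induced, then $\alpha(xy_i)=a_i$ for all $i$. So $\alpha$ violates $x$, a contradiction.

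\emph{Far networks.} Let $\Phi$ be $\delta$-far, and let $G'$ be any induced-$H$-free graph on the vertices of $G(\Phi)$. For $xy\in E(\Lambda)$, set $\alpha(xy)=1$ if and only if $xy\in E(G')$. Suppose that $\alpha$ violates $x$ with the values $a\notin R_x$, and let $\rho$ describe the edges of $G'$ among $y_1,y_2,y_3$. Take any kit of $x$, and consider its three links, its trigger of $(a,\rho)$, and the four hubs. These vertices induce $H$ in $G'$, unless some pair among them with an end in the kit was changed. The other end of that pair is a hub or lies in the same kit, so different kits account for different pairs. More than $\delta t\,\omega(\Lambda)\ge\delta n/C$ pairs were therefore changed.

\emph{The queries.} Suppose that a tester makes $q\le\min(k,t/4)$ queries. Draw $\Phi$ from $\calD_0$ and fix a satisfying $\alpha$. The tester accepts $G(\Phi,\alpha)$ with probability at least $2/3$. Each query of its run on $G(\Phi)$ concerns at most one slot, and that slot is switched with probability at most $1/t$, independently of this run. If no queried slot is switched, the two runs coincide. So the tester accepts $G(\Phi)$ with probability at least $2/3-1/4=5/12$.

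The answer to a query to $G(\Phi)$ depends on at most one relation. For fixed coins, the occurrence of a given transcript is thus an event about at most $k$ given relations. Hence $G(\Phi)$ is accepted with probability at least $5/12$ under $\calD_1$ as well. But by the previous step this probability is at most $\frac9{10}\cdot\frac13+\frac1{10}=\frac25<\frac5{12}$.
\end{proof}

\subsection{The lower bounds}\label{sec:lb}

We use three kinds of relations. A \emph{copy node} requires its three edges to be equal. A \emph{parity node} prescribes their sum modulo $2$. A \emph{constant node} prescribes the value of its first edge. Unused edges end at nodes of degree $1$.

\begin{proof}[Proof of Theorem~\ref{thm:lb}(b)]
By~\cite{BOT02}, there is $\zeta>0$ such that for infinitely many $N$ there is an $8N\times N$ matrix $M$ over $\mathbb F_2$ with three ones in each row and $O(1)$ ones in each column, in which any $\zeta N$ rows are linearly independent. We turn the system $Mz=b$ into a network with unit weights. Each equation becomes a parity node. Each variable becomes a path of copy nodes, one for each occurrence, and each of these is joined to the node of its equation.

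In $\calD_0$ we take $b=Mz$ for a uniform $z$, and in $\calD_1$ we take $b$ uniform. Any $\lfloor\zeta N\rfloor$ entries of $b$ are uniform under both. Networks from $\calD_0$ are satisfiable. Under $\calD_1$, Hoeffding's inequality and a union bound show that with probability at least $1-2^Ne^{-N}$, every $z$ violates at least $2N$ equations.

Given an assignment of the network, read each variable from one edge at its path. If an equation fails, then its node or a copy node of one of its variables is violated. Each node is blamed for $O(1)$ equations, so the network is $\Omega(1)$-far. Lemma~\ref{lem:red} with $t=N$ gives $n=O(N^2)$ and a lower bound of $\Omega(N)$.
\end{proof}

For planar networks we need weights. Fix $L\ge2$, let $\lambda:=\lceil\log_2(L+1)\rceil$, and let $\gamma_1,\ldots,\gamma_L$ be distinct nonzero elements of the field $\mathbb F$ with $2^\lambda$ elements. Consider the complete $L$-ary tree with levels $0,\ldots,L$. A value $f(\mathrm{root})\in\mathbb F$ is \emph{shared} as follows. Each internal vertex $v$ draws an independent uniform $r_v\in\mathbb F$, and gives its $i$-th child the value $f(v)+\gamma_ir_v$.

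\begin{lemma}\label{lem:share}
Let $v$ have height $j$. Given $f(v)$, the joint law of the values at any fewer than $2^j$ leaves below $v$ does not depend on $f(v)$.
\end{lemma}

\begin{proof}
For $j=0$ the set of leaves is empty. For $j\ge1$, at most one child of $v$ has $2^{j-1}$ or more of the chosen leaves below it. Given the values of the children, their subtrees are independent. By induction, only the value of the exceptional child affects the joint law. That value is uniform in $\mathbb F$, whatever $f(v)$ is.
\end{proof}

\paragraph{The planar network.}
Every tree vertex $v$ has an incoming \emph{cable} of $\lambda$ edges, which encodes an element of $\mathbb F$. An internal vertex owns a circuit. Its inputs are the value $z$ on its cable and a value $r$ on $\lambda$ unconstrained edges. It outputs $z+\gamma_ir$ on the cable of its $i$-th child.

This map is linear over $\mathbb F_2$. We lay it out as a grid, in which $2\lambda$ columns carry the input bits and $L\lambda$ rows accumulate the output bits, starting from the constant $0$. Each cell takes $O(1)$ copy and parity nodes in the plane, because two wires can be crossed using three XOR gates~\cite{McC81}. Parallel edges are avoided by inserting copy nodes. So the circuit has $O(L\lambda^2)$ nodes. Its inputs and outputs lie on its boundary in any desired order of the columns and rows. Joining the circuits along the tree therefore gives a planar graph $\Lambda$.

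Each leaf $v$ owns $\lambda$ constant nodes that force its cable to carry $f(v)$. The root owns $\lambda$ further constant nodes that force its cable to carry $0$. All nodes owned by a vertex at level $j$ have weight $L^{L-j}$. Thus $\omega(\Lambda)=O(L^{L+2}\lambda^2)$.

\begin{proof}[Proof of Theorem~\ref{thm:lb}(a)]
Let $\calD_0$ share the value $0$ and let $\calD_1$ share the value $1$. Networks from $\calD_0$ are satisfiable. Each relation depends on the value of at most one leaf, so the distributions are $(2^L-1)$-indistinguishable by Lemma~\ref{lem:share}.

Take a network from $\calD_1$ and any assignment, and let $f'(v)$ be the value on the cable of $v$. Call $v$ \emph{wrong} if $f'(v)\ne f(v)$, and \emph{broken} if it owns a violated node. The root is wrong or broken, and a wrong leaf is broken. Let $v$ be internal, wrong and not broken. Its children have the values $f'(v)+\gamma_ir'$ for some $r'$. The equation $f'(v)+\gamma_ir'=f(v)+\gamma_ir_v$ holds for at most one $i$, so at least $L-1$ children of $v$ are wrong.

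A uniform path from the root to a leaf therefore meets a broken vertex with probability at least $(1-1/L)^L\ge1/4$. It visits a given vertex at level $j$ with probability $L^{-j}$. Hence the violated nodes have total weight at least $L^L/4$, and the network is $\Omega(1/(L\lambda)^2)$-far.

By Lemma~\ref{lem:red}, with any $t\ge2^{L+2}$, testing with proximity parameter $\Omega(1/(L\lambda)^2)$ takes at least $2^L$ queries. For a given $\eps$ we may choose $L=\Theta(\eps^{-1/2}/\log(1/\eps))$.
\end{proof}

\subsection{The upper bounds}\label{sec:ub}

\paragraph{Overview.}
Throughout, $G$ is $p$-degenerate. We first delete vertices of small total weight, so that every vertex can reach, by a short random walk, the vertices that are $h$-reachable from it. We then prove the removal lemma, and apply it to two different subgraphs of $G$.

\paragraph{Locks.}
Let $W$ be the transition matrix of the simple random walk on $G^+$. A \emph{short walk} stops with probability $1/2$ before each step, so its expected length is $1$. It leads from $u$ to $v$ with probability
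\[
\kappa(u,v):=\sum_{\ell\ge0}2^{-\ell-1}W^\ell(u,v).
\]
We say that $u$ \emph{$\tau$-locks} $v$ if $\kappa(u,v)\ge\tau$. Note that $\kappa(u,u)\ge1/2$, and that $\kappa(u,v)\ge1/(4w(u))$ for every neighbor $v$ of $u$.

\begin{lemma}\label{lem:kappa}
For all vertices $u,v,z$ of $G^+$:
\begin{enumerate}[(a)]
\item $w(u)\kappa(u,v)=w(v)\kappa(v,u)$;
\item $\kappa(u,z)\ge\kappa(u,v)\kappa(v,z)$;
\item $\sum_x\kappa(u,x)\kappa(x,v)\le2\sqrt{\kappa(u,v)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the reversibility of $W$. For (b), a short walk from $u$ visits $v$ with probability at least $\kappa(u,v)$, and from its first visit onward it is a short walk from $v$. The sum in (c) equals $\frac12\sum_\ell2^{-\ell-1}(\ell+1)W^\ell(u,v)$. Now apply the Cauchy--Schwarz inequality, using $\sum_\ell2^{-\ell-1}(\ell+1)^2=6$ and $W^\ell(u,v)\le1$.
\end{proof}

A subgraph $A$ of $G$ is \emph{$\sigma$-locked} if each of its edges has an end that $\sigma$-locks the other. The weights $w$ and the probabilities $\kappa$ always refer to $G^+$, and never to $A$.

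\begin{lemma}[cleaning]\label{lem:clean}
For all $p,h,c$ and $\sigma,\eta>0$ there is $\tau>0$ with the following property. Let $A$ be a $\sigma$-locked subgraph of $G$, with an order showing that it is $(h,c)$-sparse. Then there is $Y_1\subseteq V(A)$ with $w(Y_1)\le\eta n$ such that every vertex of $A-Y_1$ $\tau$-locks $o$ and all vertices that are $h$-reachable from it in $A-Y_1$.
\end{lemma}

\begin{proof}
Let $s:=4(2p+1)^2/\eta$. Call $v\in V$ \emph{small} if $w(v)\le s$, and \emph{big} otherwise. If $v$ is small, or at least half of its $G^+$-neighbors are small, then $\kappa(v,o)\ge1/(16s)$. Every other vertex $v$ is big and satisfies $w(v)\le2(1+b_v)$, where $b_v$ is the number of its big neighbors. There are at most $(2p+1)n/s$ big vertices, and they induce a $p$-degenerate graph. So these other vertices have total weight at most $2(2p+1)^2n/s=\eta n/2$. We put those that lie in $A$ into $Y_1$.

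Let $\tau_1:=\min(\sigma,1/2)$. For $r=1,\ldots,h-1$ we choose $\tau_{r+1}\le\tau_r^2$ as follows. Call $(v,a)$ a \emph{deficient pair} if $a$ is $h$-reachable from $v$ in $A$ and $\kappa(v,a)<\tau_{r+1}$. Put into $Y_1$ every vertex $x$ of $A$ that $\tau_r$-locks both members of a deficient pair. By Lemma~\ref{lem:kappa}(a) and (c), these vertices have total weight at most
\[
\frac1{\tau_r^2}\sum_{(v,a)}\sum_xw(x)\kappa(x,v)\kappa(x,a)
=\frac1{\tau_r^2}\sum_{(v,a)}w(v)\sum_x\kappa(v,x)\kappa(x,a)
\le\frac{2c(2p+1)\sqrt{\tau_{r+1}}}{\tau_r^2}\,n,
\]
where $(v,a)$ ranges over the deficient pairs. We take $\tau_{r+1}$ small enough for this to be at most $\eta n/(2h)$. Then $w(Y_1)\le\eta n$.

We show by induction on $r\le h$ that $\kappa(v,a)\ge\tau_r$ whenever $A-Y_1$ has a path with $r$ vertices from $v$ to its highest vertex $a$. For $r=1$ we have $v=a$. Consider such a path with $r+1$ vertices, and let $x$ be its second vertex. By induction, $x$ $\tau_r$-locks $a$. If $v$ $\sigma$-locks $x$, then $\kappa(v,a)\ge\tau_r^2\ge\tau_{r+1}$ by Lemma~\ref{lem:kappa}(b). Otherwise $x$ $\sigma$-locks $v$, so it $\tau_r$-locks both $v$ and $a$. Since $x\notin Y_1$, the pair $(v,a)$ is not deficient. The lemma follows with $\tau:=\min(\tau_h,1/(16s))$.
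\end{proof}

\paragraph{The removal lemma.}
The next lemma allows disconnected forbidden graphs, and copies that share edges.

\begin{lemma}[induced removal]\label{lem:removal}
For all $p,h,c$ and $\sigma,\eta>0$ there is $q$ with the following property. Let $\calF$ be a family of nonempty marked graphs with at most $h$ vertices each. Let $A$ be a $\sigma$-locked, $(h,c)$-sparse subgraph of $G$, marked in any way. Then one of the following holds.
\begin{enumerate}[(i)]
\item There is $Y\subseteq V(A)$ with $w(Y)\le2\eta n$ such that $A-Y$ has no induced copy of a member of $\calF$.
\item With probability at least $9/10$, the set $\bX_q$ contains the vertices of an induced copy in $A$ of a member of $\calF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $Y_1$ and $\tau$ from Lemma~\ref{lem:clean}. Choose a maximal list $\calK$ of induced copies of members of $\calF$ in $A-Y_1$, with repetitions allowed, such that each vertex $v$ lies in at most $w(v)$ of them. Let $Y_2$ be the set of vertices that reach this limit. By maximality $Y_2$ meets every copy in $A-Y_1$, and $w(Y_2)\le h|\calK|$. If $|\calK|\le\eta n/h$, then (i) holds with $Y=Y_1\cup Y_2$.

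So assume that $|\calK|>\eta n/h$. We thin $\calK$ in four steps. Each step keeps a fraction that depends only on $h$ and $c$.

\emph{Step 1: one ordered graph.} Keep the copies of the most frequent isomorphism type, as ordered marked graphs. They are now embeddings $\phi$ of one ordered marked graph $F$, whose vertices we call \emph{roles}. For a role $x$, let $F_x$ be the component of $x$ in the subgraph induced by the roles that are at most $x$. Let $N_x$ be the set of roles outside $F_x$ that have a neighbor in $F_x$. All of them are higher than $x$, and $\phi(a)$ is $h$-reachable from $\phi(x)$ in $A-Y_1$ for every $a\in N_x$.

The \emph{parent} of $x$ is the lowest role in $N_x$. If $N_x$ is empty, the parent is an extra role $o$, and we put $\phi(o):=o$ for every copy. If $y\ne o$ is the parent of $x$, then $F_x\subseteq F_y$, and so
\begin{equation}\label{eq:nested}
N_x\setminus\{y\}\subseteq N_y.
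\end{equation}
By Lemma~\ref{lem:clean}, $\phi(x)$ $\tau$-locks $\phi(y)$ whenever $y$ is the parent of $x$.

\emph{Step 2: role consistency and separation.} Give each vertex of $A$ an independent uniform color from $V(F)\cup\{\bot\}$. Keep a copy $\phi$ if
\begin{itemize}
\item $\phi(x)$ has the color $x$ for every role $x$, and
\item every vertex outside the copy that is a higher $A$-neighbor of one of its vertices has the color $\bot$.
\end{itemize}
This prescribes the colors of at most $hc$ vertices. Fix a coloring that keeps at least an $(h+1)^{-hc}$ fraction of the copies.

\emph{Step 3: locked roles.} For each role $x$ and each $a\in N_x$, let every vertex of color $x$ guess a uniform vertex among those that are $h$-reachable from it. Keep $\phi$ if, for all such $x$ and $a$, the guess of $\phi(x)$ for $a$ is $\phi(a)$. Some choice of guesses keeps at least a $c^{-h^2}$ fraction of the copies. From now on,
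\begin{equation}\label{eq:locked}
\text{two copies that agree on a role $x$ also agree on $N_x$.}
\end{equation}

\emph{Step 4: density.} At least $\gamma n$ copies remain, where $\gamma>0$ depends only on $h,c,\eta$. Let $\beta:=\gamma/(4p+2)$. As long as some vertex $v\in V$ lies in at least one but fewer than $\beta w(v)$ copies, discard these copies. Each vertex is used at most once, so at most $\beta w(V)\le\gamma n/2$ copies are lost. Now every vertex $u$ of a copy lies in at least $\beta w(u)$ copies, always in the same role. This also holds for $u=o$, since $\gamma n/2\ge\beta n$.

\emph{The search.} We treat the roles from the highest to the lowest. For each role $x$ we choose a copy $\phi_x\in\calK$ and visit the vertex $\psi(x):=\phi_x(x)$. We begin with $\psi(o):=o$. Let $y$ be the parent of $x$, let $u:=\psi(y)$, and put
\[
B:=\{\phi(x):\ \phi\in\calK,\ \phi(y)=u\}.
\]
At least $\beta w(u)$ copies have $\phi(y)=u$, and each $b\in B$ lies in at most $w(b)$ copies. So $w(B)\ge\beta w(u)$. Every $b\in B$ $\tau$-locks $u$, and Lemma~\ref{lem:kappa}(a) gives
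\[
\sum_{b\in B}\kappa(u,b)=\sum_{b\in B}\frac{w(b)}{w(u)}\,\kappa(b,u)\ge\beta\tau.
\]
The search runs short walks from $u$ until one ends at some $b\in B$. It then picks $\phi_x\in\calK$ with $\phi_x(x)=b$ and $\phi_x(y)=u$. The expected number of steps, over all roles, is at most $h/(\beta\tau)$. By Markov's inequality, the search ends within $q:=\lceil10h/(\beta\tau)\rceil$ steps with probability at least $9/10$.

\emph{The result is an induced copy.} We claim that $\phi_x(a)=\psi(a)$ for all $a\in N_x$, by induction in the order of the search. Suppose that $N_x\ne\emptyset$, and let $y$ be the parent of $x$. For $a=y$ the claim holds by the choice of $\phi_x$. Any other $a\in N_x$ lies in $N_y$ by~\eqref{eq:nested}. The copies $\phi_x$ and $\phi_y$ agree on $y$, so $\phi_x(a)=\phi_y(a)=\psi(a)$ by~\eqref{eq:locked} and induction.

The map $\psi$ preserves marks, and it is injective because $\psi(x)$ has the color $x$. Let $xa$ be an edge of $F$ with $a$ higher than $x$. Then $a\in N_x$, so $\psi(x)\psi(a)=\phi_x(x)\phi_x(a)$ is an edge of $A$. Conversely, let $\psi(x)\psi(a)$ be an edge of $A$ in which $\psi(a)$ is the higher end. Then $\psi(a)$ is a higher neighbor of $\phi_x(x)$, and its color is $a\ne\bot$. By Step 2 it lies in the copy $\phi_x$, and so it equals $\phi_x(a)$. Since $\phi_x$ is induced, $xa$ is an edge of $F$. This proves (ii).
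\end{proof}

\paragraph{Minor-closed classes.}
We now apply the removal lemma to the visible graph.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\calP$ is nonempty, so that the graph with no vertices is completable. Take $p$ from Fact~\ref{fact:fragile}, take $d$ and $\eta$ from Section~\ref{sec:heavy}, and take $D\ge1$ from Fact~\ref{fact:fragile} for this $\eta$. Let $\calF$ be the family of marked graphs of treedepth at most $D+d$ that are not completable, but all of whose proper induced subgraphs are. No member of $\calF$ is an induced subgraph of another, so $\calF$ is finite up to isomorphism by Fact~\ref{fact:wqo}. Let $h\ge2$ bound the number of vertices of its members. Take $n_0$ from Lemma~\ref{lem:pad}, and take $q$ from Lemma~\ref{lem:removal} with $c=D$ and $\sigma=1/(4d+4)$. All these depend only on $\calC$, $\calP$ and $\eps$.

If $n<2n_0$, the tester reads the whole graph. Otherwise it runs $\Explore(q)$, queries the degrees of the vertices of $\bS_q$, and reads the lists of the light ones. This determines $G_0[\bS_q]$. The tester rejects if and only if this marked graph is not completable. It never rejects a member of $\calP\cap\calC$.

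Let $G\in\calC$ be $\eps$-far from $\calP\cap\calC$. Take $Z$ from Fact~\ref{fact:fragile} and put $A:=G_0-Z$. This graph has treedepth at most $D$, so it is $(h,D)$-sparse. Each of its edges has a light end, so it is $\sigma$-locked. We apply Lemma~\ref{lem:removal}. In case (ii), with probability at least $9/10$ the graph $G_0[\bS_q]$ has an induced subgraph from $\calF$, and the tester rejects.

It remains to rule out case (i). There $A-Y$ has no induced copy of a member of $\calF$, and $w(Y\cup Z)\le3\eta n$. At least $n/2\ge n_0$ light vertices remain, and they are unmarked. By Lemma~\ref{lem:pad}, we can bring back the vertices of $Y\cup Z$ as unmarked vertices with a common neighborhood $T$, where $|T|\le d$, without creating such a copy. Call the result $A'$. The treedepth of $A'-T$ is at most $D$, so that of $A'$ is at most $D+d$. If $A'$ were not completable, then a minimal induced subgraph that is not completable would belong to $\calF$. Hence $A'$ has a completion $G'\in\calP\cap\calC$.

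By~\eqref{eq:cost}, the graphs $G$ and $G'$ differ in at most $\eps n/4$ pairs that meet $Y\cup Z$. All other differences are pairs of heavy vertices. Both graphs are $p$-degenerate, so each has at most $\eps n/4$ edges among these vertices. Thus $G$ and $G'$ differ in at most $3\eps n/4$ pairs, a contradiction.

In the random neighbor model, $\Explore(q)$ can be run as it is. For each $v\in\bS_q$ we sample many neighbors. If more than $d$ distinct ones appear, we declare $v$ heavy, and otherwise we take them as its list. Until $\min(\deg(v),d+1)$ neighbors have appeared, each sample is new with probability at least $1/(d+1)$. So a number of samples depending only on $d$ and $q$ makes all answers correct with probability at least $9/10$. Graphs with $n<2n_0$ are read by sampling in the same way. The total error probability is at most $1/5$.
\end{proof}

\paragraph{Pair queries.}
With pair queries the tester sees $G[\bS_q]$ itself. We keep those edges between hubs that are strongly locked, and delete those that are so weakly locked that the branching walk is unlikely to meet both ends. A gap separates the two kinds.

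\begin{proof}[Proof of Theorem~\ref{thm:pair}]
We may assume that the members of $\calF$ are nonempty. Let $h\ge2$ bound their numbers of vertices, and let all graphs of $\calC$ be $(h,c)$-sparse. Put $p:=c$, and take $d$, $\eta$ and $n_0$ as before. No vertices are marked in this proof. Let $\sigma_0:=1/(4d+4)$. Given $\sigma_j$, let $q_j$ be the number from Lemma~\ref{lem:removal} for $\sigma=\sigma_j$, and choose $0<\sigma_{j+1}<\sigma_j$ with
\[
2^{4q_j+1}c(2p+1)\sigma_{j+1}\le1/10.
\]
Let $J:=\lceil c(2p+1)/\eta\rceil$ and $q:=\max_{j<J}q_j$. If $n<2n_0$, the tester queries all pairs. Otherwise it runs $\Explore(q)$ and queries all pairs in $\bS_q$. It rejects if and only if it sees an induced copy of a member of $\calF$.

Let $G\in\calC$ be $\eps$-far from induced-$\calF$-freeness, and fix an order showing that it is $(h,c)$-sparse. The \emph{strength} of an edge $uv$ is $\max(\kappa(u,v),\kappa(v,u))$. Let $Z_j$ be the set of lower ends of the edges whose strength lies in $[\sigma_{j+1},\sigma_j)$. Each vertex lies in at most $c$ of these sets, so $w(Z_j)\le\eta n$ for some $j<J$. Fix this $j$, and call an edge \emph{weak} if its strength is less than $\sigma_{j+1}$. An edge with a light end has strength at least $\sigma_0$. So weak edges join heavy vertices, and there are at most $\eps n/4$ of them.

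Let $A$ be $G-Z_j$ without its weak edges. It is $\sigma_j$-locked and $(h,c)$-sparse, and we apply Lemma~\ref{lem:removal}. In case (i), Lemma~\ref{lem:pad} and~\eqref{eq:cost} give an induced-$\calF$-free graph that differs from $G$ in at most $\eps n/2$ pairs. This is impossible. So with probability at least $9/10$, the set $\bX_{q_j}$ contains an induced copy in $A$ of a member of $\calF$. That copy is induced in $G$, unless $\bX_{q_j}$ contains both ends of a weak edge.

To bound the probability of this event, let $\Omega:=w(V)+n$, and start the branching walk at a vertex drawn from the stationary law $w/\Omega$. Two given particles are at distance $\ell\le2q_j$ in the family tree. By reversibility, they are at $u$ and $v$ with probability
\[
w(u)W^\ell(u,v)/\Omega\le2^{2q_j+1}w(u)\kappa(u,v)/\Omega.
\]
The starting vertex is $o$ with probability $n/\Omega$. So for the walk started at $o$, the corresponding probability is at most $2^{2q_j+1}w(u)\kappa(u,v)/n$. We sum this over the at most $4^{q_j}$ ordered pairs of particles, and over the weak edges $uv$ with lower end $u$. Each $u$ has at most $c$ such edges, so the sum is at most $2^{4q_j+1}c(2p+1)\sigma_{j+1}\le1/10$. Hence the tester rejects with probability at least $4/5$.
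\end{proof}

\section{Further Discussion}

\begin{enumerate}
\item The proof of Theorem~\ref{thm:main} uses only that $\calC$ is hereditary and satisfies the conclusion of Fact~\ref{fact:fragile}. It therefore applies to every hereditary class of bounded degeneracy that is fractionally treedepth-fragile in the sense of~\cite{DS20}. By Theorem~\ref{thm:lb}(b), excluding a subdivision instead of a minor is not enough.

\item Both hypotheses of Theorem~\ref{thm:pair} are needed. The family must be finite, since $3$-colorability of bounded-degree graphs takes linearly many queries~\cite{BOT02}. Bounded expansion cannot be relaxed to bounded degeneracy, since $C_4$-freeness is defined by three forbidden induced subgraphs and is not testable there~\cite{ELR24}.

\item Theorem~\ref{thm:main} gives no explicit bound on the number of queries, because it relies on Fact~\ref{fact:wqo}. In particular it does not recover the polynomial bound of~\cite{PY26} for outerplanar graphs. It would be interesting to know which minor-closed classes admit a polynomial bound for every $H$. By Theorem~\ref{thm:lb}(a), such a class must exclude a planar graph, and so it has bounded treewidth~\cite{RS86}. We also do not know whether pair queries give a polynomial bound on planar graphs.
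\end{enumerate}

\end{document}
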